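\documentclass[11pt]{article}
\usepackage[a4paper,left=2.5cm,right=2.5cm,top=3cm,bottom=2cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcounter{cnd}
\newenvironment{cond}{\par\smallskip\refstepcounter{cnd}\noindent\textbf{Cond~\thecnd:}}{\par\smallskip}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\artanh}{artanh}

\title{Stochastic Ising models in high dimension:\\ periodic orbits and invariant laws that are not Gibbs}
\author{Claude}
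\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Holley and Stroock proved in 1977 that in dimensions one and two, all the invariant measures of a finite-range stochastic Ising model are Gibbs measures, whether or not the interaction is translation-invariant. We show that this theorem fails in high dimension. For all large $d$, we construct bounded nearest-neighbour ferromagnetic couplings on $\ZZ^d$ whose Glauber dynamics has a non-constant periodic orbit, and an invariant measure that is neither reversible nor Gibbs. With couplings of both signs, the same happens in a model having a unique Gibbs measure, so that uniqueness does not imply ergodicity. Our couplings are not translation-invariant. The proof reads the space-time diagram in a space direction, which resembles a construction of Casse and Marcovici for probabilistic cellular automata.
\end{abstract}

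{\footnotesize\tableofcontents}
\newpage

A stochastic Ising model, or Glauber dynamics, is a Markov process in which each spin of a lattice is repeatedly resampled from its equilibrium law given the other spins. The Gibbs measures of the interaction are exactly its reversible measures. On a finite set of sites, there is no other invariant measure and no oscillation can persist, since the free energy decreases with time. On an infinite lattice this argument is incomplete, because free energy may flow in from infinity.

This article is about three forms of the resulting question, for bounded finite-range interactions on $\ZZ^d$ and rates bounded away from zero. Is every invariant measure a Gibbs measure? Is the dynamics ergodic whenever the Gibbs measure is unique? Are periodic orbits impossible? We prove that when $d$ is large, the three answers are negative.

\medskip

Holley~\cite{Holley} gave a positive answer to the first question, in any dimension, when both the model and the measure are translation-invariant. Holley and Stroock~\cite{HS} removed these two assumptions for $d\leq 2$. The case $d\geq3$ and the question of ergodicity were left open, see Chapter~IV of Liggett's book~\cite{Liggett}. For $d\leq2$, and again without translation invariance, Jahnel and K\"oppl~\cite{JK} proved that all the limit points of the dynamics are Gibbs measures, which answers the other two questions in these dimensions. In general dimension, ergodicity is known under extra assumptions, such as strong spatial mixing~\cite{SZ}, or ferromagnetism together with uniqueness~\cite[Section IV.2]{Liggett}. Marcovici and Taati~\cite{MT} recently proved it for positive-rate systems with an invariant product measure, and they list convergence to the set of Gibbs measures as an open question. Periodic orbits have been obtained for driven, non-reversible dynamics~\cite{MS,JKu}. We know of no earlier counterexample to any of the three statements above.

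\medskip

Our construction resembles one of Casse and Marcovici~\cite{CM}. They showed that the stationary space-time diagram of certain probabilistic cellular automata can also be generated column after column, by another automaton running in a space direction. Exchanging the two directions gave them invariant measures having neither a product form nor a Markovian one~\cite[Sections 3.1 and 4.3]{CM}. We design an Ising model whose space-time diagram can be generated in a similar manner, from infinity towards the origin. In~\cite{CM} the sideways description is exact. Here it is approximate, and it comes from very weak links, which carry information inwards in large numbers and almost none outwards. Each sideways step turns slow oscillations into faster ones.

The results are stated in Section~\ref{sec:def} (Theorems~\ref{theo:ferro} and~\ref{theo:unique}, and Table~\ref{table:res}). Section~\ref{sec:net} describes the couplings, which form a tree of finite pieces called gates. One gate is studied in Section~\ref{sec:gate}. It is modelled on the Ising model on a tree in the regime where boundary conditions reach the root but relaxation is fast, identified by Berger, Kenyon, Mossel and Peres~\cite{BKMP}. The sideways construction is carried out in Section~\ref{sec:side}, and the theorems are deduced in Section~\ref{sec:end}. Two computations of a standard kind are postponed to the last section.

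\section{Definitions and presentation of the results}\label{sec:def}

\subsection{Introductory example}

Call \emph{square wave} of period $P$ the $P$-periodic function equal to $1$ on $[0,P/2)$ and to $-1$ on $[P/2,P)$. If $q$ is the square wave of period $3$, then
\[
t\longmapsto q(t-1)+q(t)+q(t+1)
\]
is the square wave of period $1$. Consider now a rooted ternary tree in which each vertex instantly takes the majority value of its children. By the identity above, this system has a solution in which the vertices of depth $k$ follow suitably shifted square waves of period $3^k$. Its space-time diagram is best read sideways, since the whole trajectory of a vertex is computed from the trajectories of its children.

In this example, the root oscillates quickly although remote vertices are very slow. This is what we need, because the edges of a tree drawn in $\ZZ^d$ become long, and long edges are slow. The example is only a guide: in an Ising model, a parent also acts on its children, and thermal noise blurs the phases. Most of the work below consists in making these two effects negligible.

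\subsection{Glauber dynamics and its invariant measures}

Let $J=(J_{xy})$ be a bounded family of real numbers, called \emph{couplings}, indexed by the nearest-neighbour edges of $\ZZ^d$. A \emph{Gibbs measure} is a probability measure on $\{-1,1\}^{\ZZ^d}$ whose conditional law in any finite set $\Lambda$, given the spins outside, is proportional to $\exp\big(\sum J_{xy}\sigma(x)\sigma(y)\big)$, the sum being over the edges meeting $\Lambda$.

\begin{definition}\label{def:glauber}
Each site carries an independent Poisson process of rate $1$, whose points have independent \emph{marks} of density $p(z)=1/(2\cosh^2z)$. At a point of mark $Z$ at site $x$, the spin $\sigma(x)$ is replaced by the sign of $H+Z$, where $H=\sum_yJ_{xy}\sigma(y)$ is the \emph{local field} at $x$. The resulting Feller process is the (heat-bath) \emph{Glauber dynamics}, and $S(t)$ denotes its semigroup.
\end{definition}

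The new spin has mean $\tanh H$, so the flip rates are bounded above and away from zero. A measure $\nu$ is \emph{invariant} if $\nu S(t)=\nu$ for all $t$. The dynamics is \emph{ergodic} if $\nu S(t)$ converges to a limit that does not depend on $\nu$. A \emph{periodic orbit} is a map $t\mapsto\nu S(t)$ which is periodic and not constant. Gibbs measures are reversible, hence invariant~\cite[Section IV.2]{Liggett}.

On finite graphs we also use \emph{external fields}, possibly depending on time, which are added to the local field. When the couplings are non-negative, the dynamics is \emph{monotone}: for given Poisson points and marks, the configuration is a non-decreasing function of the initial configuration and of the external fields.

\subsection{Main results}

There is an integer $d_0$ for which the two following statements hold.

\begin{theorem}\label{theo:ferro}
For any $d\geq d_0$, there exist nearest-neighbour couplings $J_{xy}\in[0,2]$ on $\ZZ^d$ whose Glauber dynamics has a periodic orbit, and an invariant measure that is neither reversible nor Gibbs.
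\end{theorem}

\begin{theorem}\label{theo:unique}
For any $d\geq d_0$, there exist nearest-neighbour couplings $J_{xy}\in[-2,2]$ on $\ZZ^d$ having a unique Gibbs measure, and whose Glauber dynamics has a periodic orbit and an invariant measure that is not reversible. In particular, this dynamics is not ergodic.
\end{theorem}

Negative couplings cannot be avoided in Theorem~\ref{theo:unique}, since a ferromagnet with a unique Gibbs measure is ergodic.

\begin{table}[ht]
\centering
\begin{tabular}{|l|c|c|}
\hline
Statement & $d\leq2$ & $d\geq d_0$\\
\hline\hline
Every invariant measure is Gibbs & true~\cite{HS} & false (Theorem~\ref{theo:ferro})\\
There is no periodic orbit & true~\cite{JK} & false (Theorem~\ref{theo:ferro})\\
A unique Gibbs measure implies ergodicity & true~\cite{JK} & false (Theorem~\ref{theo:unique})\\
\hline
\end{tabular}
\caption{Glauber dynamics of bounded finite-range interactions on $\ZZ^d$, with no assumption of translation invariance.}\label{table:res}
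\end{table}

\begin{remark}
Our couplings belong to the class treated in~\cite{HS,JK}, but they are not translation-invariant. We do not settle the three questions for translation-invariant interactions, which is the default setting of~\cite{MT}, nor for $3\leq d<d_0$. The value of $d_0$ given by Lemma~\ref{lem:embed} is huge, and we have not tried to reduce it.
\end{remark}

\section{A tree of gates in $\ZZ^d$}\label{sec:net}

The two theorems are proved together. We speak of \emph{model F} for the ferromagnet and of \emph{model U} for the model with a unique Gibbs measure. Set
\[
b=3^{4000},\qquad \theta=b^{-0.51},\qquad \lambda=\tanh 2.
\]
Let $n_0$ be a multiple of $10$, and for $k\geq0$, set
\[
n_k=2^kn_0,\qquad P_k=b^{n_k/100}=3^{40n_k},\qquad K_k=2^{30n_k},\qquad \eps_k=P_k^{-40}/b.
\]
A gate of level $k$ will have height $n_k$, period $P_k$, and response time at most $K_k$. The letter $C$ and the notation $O(\cdot)$ stand for constants that may depend on $b$ but on no other parameter, and $n_0$ is taken large compared with all of them. Note that $P_k$ is an odd integer and that, since $3^{40}>2^{63}$,
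\begin{equation}\label{eq:scales}
P_{k+1}=P_k^2,\qquad K_k\leq K_{k+1}\leq P_k/1000.
\end{equation}

\subsection{Wires, gates and weak links}

To each finite word $v$ on the alphabet $\{1,\dots,b\}$, of length $|v|=j\geq 0$, we associate a \emph{wire} $W_v$ of \emph{depth} $j$. It is a copy of the rectangle $\{0,\dots,5\cdot2^j\}\times\{0,\dots,j+3\}$, with coupling $2$ on each edge. Its two \emph{terminals} are the corners $o_v=(0,0)$ and $i_v=(5\cdot2^j,0)$.

\begin{definition}
Let $|v|=n_k-n_0$. The \emph{gate} $G_v$, of \emph{level} $k$, consists of:
\begin{itemize}
\item the wires $W_w$ such that $v$ is a prefix of $w$ and $|w|-|v|<n_k$;
\item an edge $\{i_w,o_{wc}\}$ of coupling $\artanh\theta$, for each word $w$ and letter $c$ such that $W_w$ and $W_{wc}$ are both among these wires;
\item a \emph{tail} of two extra sites $o'_v,o''_v$, with edges $\{o_v,o'_v\}$ and $\{o'_v,o''_v\}$ of coupling $2$.
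\end{itemize}
Its \emph{inputs} are the sites $i_w$ of $G_v$ with $|w|-|v|=n_k-1$. For such a word $w$, the gates $G_{w1},\dots,G_{wb}$ have level $k+1$, and are called \emph{children} of $G_v$.
\end{definition}

A gate of level $k$ has at most $b^{n_k}=P_k^{100}$ wires and at most $b^{2n_k}$ sites. Each input $i_w$ is joined to the children $G_{wc}$ by \emph{weak links}, as follows.
\begin{itemize}
\item In model F, the edge $\{i_w,o_{wc}\}$ has coupling $\eps_k$.
\item In model U, the edge $\{i_w,o''_{wc}\}$ has coupling $-\eps_k$, and the edge $\{i_w,o_{wc}\}$ has coupling
\[
\eps_k^*=\artanh(\lambda^2\tanh\eps_k)=\lambda^2\eps_k+O(\eps_k^3),\qquad 0<\eps_k^*\leq\eps_k.
\]
\end{itemize}
The \emph{output} of $G_v$ is the function
\[
\omega=\sigma(o_v)\ \text{ in model F},\qquad
\omega=\tfrac12\big(\lambda\sigma(o'_v)+\sigma(o''_v)\big)\ \text{ in model U}.
\]
In both cases, $\omega$ is odd, non-decreasing, and takes values in $[-1,1]$.

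\begin{lemma}\label{lem:embed}
The graph formed by the gates and the weak links is isomorphic to a subgraph of $\ZZ^{d_0}$, with $d_0=3b+2$.
\end{lemma}

\begin{proof}
We first draw the bottom sides of the wires in $\ZZ\times(\ZZ^b)^3$, with coordinates $(z,\alpha,\beta,\gamma)$. Let $e_1,\dots,e_b$ be the basis of $\ZZ^b$, and $a(v)=\sum_{r=1}^{|v|}2^re_{v_r}$. The map $a$ is injective, by uniqueness of binary expansions. Put
\[
i_v=(3|v|,a(v),0,0),\qquad o_{vc}=(3|v|,a(v),0,e_c).
\]
These two sites are neighbours. We join $o_{vc}$ to $i_{vc}$ in three stages, each displacement following a shortest lattice path:
\begin{enumerate}
\item increase $z$ by $1$, then move $\beta$ from $0$ to $a(vc)$;
\item increase $z$ by $1$, then move $\alpha$ from $a(v)$ to $a(vc)$ and $\gamma$ from $e_c$ to $0$;
\item increase $z$ by $1$, then move $\beta$ back to $0$.
\end{enumerate}
With $j=|vc|$, this path is self-avoiding and has length $3+2(2^{j+1}-2)+2^j+1=5\cdot2^j$. The paths are disjoint. Indeed, the word $vc$ can be read from $(\alpha,\gamma)$ when $z=3j-3$ or $z=3j-2$, from $\beta$ when $z=3j-1$, and from $\alpha$ when $z=3j$. In the hyperplane $z=3j$, paths of depth $j$ have $\gamma=0$, while those of depth $j+1$ have $\gamma\neq0$.

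When $vc$ has a tail, put $o'_{vc}=(3|v|,a(v),-e_c,e_c)$ and $o''_{vc}=(3|v|,a(v),-e_c,0)$. These sites are distinct, lie on no path since $\beta$ has a negative entry, and form a unit square with $o_{vc}$ and $i_v$. For the empty word, draw the path on the $z$-axis from $-5$ to $0$, and the tail at $-6$ and $-7$. Finally, use one more coordinate for the width of the wires.
\end{proof}

For $d\geq d_0$, we place this graph in $\ZZ^d$ and give coupling $0$ to all the other edges.

\subsection{The Gibbs measure of model U}

\begin{proposition}\label{prop:unique}
Model U has a unique Gibbs measure.
\end{proposition}

\begin{proof}
Consider the square formed by an input $i$ of a gate of level $k$ and the sites $o,o',o''$ of one of its children. Summing the weight of these four edges over $\sigma(o')$ and $\sigma(o'')$ gives a constant multiple of
\[
\big(1-\lambda^2\tanh\eps_k\,\sigma(i)\sigma(o)\big)\big(1+\tanh\eps_k^*\,\sigma(i)\sigma(o)\big)=1-\tanh^2\eps_k^*,
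\]
which does not depend on the spins. Let $V$ consist of the gates of level at most $k$ and of finitely many sites lying in no gate. Let $\Lambda$ be the union of $V$ and of the tails of level $k+1$. By the computation above, whatever the spins outside $\Lambda$, the conditional law of the spins in $V$ is the Ising measure on $V$ with free boundary condition. Any finite set is contained in such a $V$, so all the Gibbs measures coincide. Existence follows from compactness.
\end{proof}

\section{Behaviour of a single gate}\label{sec:gate}

In this section, $G$ is a gate of level $k$, without its weak links, and we write $n,P,K$ for $n_k,P_k,K_k$. We say that $G$ is \emph{in the field $h$} when the external field $h$ acts on each of its inputs. For a constant $h$, the corresponding Ising measure is denoted by $\pi_h$. The following facts on wires are proved in Section~\ref{sec:annex}.

\begin{lemma}\label{lem:wire}
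Consider a wire of depth $j$.
\begin{enumerate}
\item Without external field, the correlation $\rho_j$ between its two terminal spins is at least $3/4$.
\item Put constant external fields in $[-b,b]$ on the terminals, and possibly attach a tail. For $s\geq1$, from any initial configuration and at any time larger than $Cs2^{14j}$, the Glauber dynamics is within $e^{-s}$ of equilibrium in total variation.
\end{enumerate}
\end{lemma}

\subsection{Constant fields}

Since $b\theta$ is large, a gate amplifies a tiny field up to saturation.

\begin{proposition}\label{prop:static}
There exists $m_k\in[2/3,1]$ such that $|\pi_h(\omega)-m_k|\leq P^{-50}$ for all $h\in[P^{-43},1]$.
\end{proposition}

\begin{proof}
We sum over the spins from the inputs downwards. If a wire of depth $j$ has an effective field $x$ on its terminal $i$, then the magnetization of its terminal $o$, before linking it to the parent wire, is $\rho_j\tanh x$. The $b$ wires linked to the same parent thus create the effective field $b\artanh(\theta\rho_j\tanh x)$. In terms of $y=\tanh x$, one step of this recursion is the map
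\[
F_j(y)=\tanh\big(b\artanh(\theta\rho_jy)\big).
\]
We start from $y=\tanh h\geq\frac34P^{-43}$, and make $n-1$ steps.

As $\tanh x\geq\frac34\min(x,1)$ for $x\geq0$, and $b\theta\rho_j\geq\frac34b^{0.49}$, we have $F_j(y)\geq\min(b^{0.48}y,3/4)$ on $[0,1]$. Since $(b^{0.48})^{9n/10}=P^{43.2}$, we get $y\geq3/4$ after $9n/10$ steps. On $[3/4,1]$, we have
\[
F_j\geq0.99\qquad\text{and}\qquad 0\leq F_j'\leq8b\exp(-b^{0.49})\leq b^{-10}.
\]
After the remaining $n/10-1$ steps, the values of $y$ coming from different fields $h$ are therefore at least $0.99$, and differ by at most $b^{10-n}\leq P^{-50}$.

Let $\rho$ be the correlation of the first wire of $G$. Then $\pi_h(\omega)=\rho y$ in model F. In model U, the two tail spins have means $\lambda\rho y$ and $\lambda^2\rho y$, so that $\pi_h(\omega)=\lambda^2\rho y$. As $\lambda^2>0.92$, we can take $m_k=\pi_1(\omega)$.
\end{proof}

Since $\sqrt b\,\theta$ is small, a gate also forgets its initial state quickly. To show this, we use a weighted contraction as in~\cite{BKMP,Hayes}, and the censoring inequality of Peres and Winkler~\cite[Theorem~1.1]{PW}, which reads as follows. In a finite ferromagnetic Ising model with constant external fields, start from the all-plus configuration and perform heat-bath updates along a given sequence of sites. Then deleting some of the updates makes the final law stochastically larger. The symmetric statement holds for the all-minus configuration.

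\begin{proposition}\label{prop:mix}
In a constant field $h\in[-1,1]$, from any initial configuration and at any time $t\geq K$, the law of $G$ is within $P^{-50}$ of $\pi_h$ in total variation.
\end{proposition}

\begin{proof}
We regard the tail as part of the first wire.

$\bullet$ Consider first the \emph{block chain}, whose rounds alternately resample all the wires of even depth and all the wires of odd depth, according to their conditional laws. Flipping one spin adjacent to a wire changes the field on one terminal by $2\artanh\theta$. This changes the probability that this terminal is $+1$ by at most $\theta$, and leaves unchanged the law of the wire given this terminal. Hence we can couple two block chains so that the probabilities $p_w$ of a disagreement in $W_w$ satisfy, when $W_w$ has just been resampled,
\[
p_w\leq\theta\sum_{W_{w'}\text{ adjacent to }W_w}p_{w'}.
\]
Let $r(w)\in\{0,\dots,n-1\}$ be the depth of $W_w$ relative to the first wire. If $p_{w'}\leq Ab^{-r(w')/2}$ for the adjacent wires, then $p_w\leq2\theta\sqrt b\,Ab^{-r(w)/2}$, and $2\theta\sqrt b\leq1/3$. We can start with $A=b^{n/2}$. After $n^2$ rounds, we thus have $p_w\leq b^{n/2}3^{1-n^2}$ for all $w$.

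$\bullet$ Now take $n^2$ consecutive time intervals of length $Cn^22^{28n}$. Their total length $T$ is at most $K$. Censor the Glauber dynamics so that only even wires and only odd wires are updated in alternate intervals. All the wires of $G$ have depth at most $2n$. By Lemma~\ref{lem:wire} with $s=n^2$, the censored dynamics at time $T$ is within $n^2b^ne^{-n^2}$ of the block chain after $n^2$ rounds.

Let $Y^+$ and $Y^-$ be the uncensored dynamics started from all plus and all minus, with the same points and marks. Applying the censoring inequality conditionally on the Poisson times, we get
\begin{align*}
\PP\big(Y^+(T)\neq Y^-(T)\big)&\leq\frac12\sum_{x\in G}\big(\EE Y^+_x(T)-\EE Y^-_x(T)\big)\\
&\leq b^{2n}\big(b^{n/2}3^{1-n^2}+2n^2b^ne^{-n^2}\big)\leq P^{-50}.
\end{align*}
Any other trajectory, including a stationary one, lies between $Y^-$ and $Y^+$. The result follows.
\end{proof}

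\subsection{Periodic fields}

A measurable function $h:\RR\to[-1,1]$ is a \emph{drive} of level $k$ if it satisfies:
\begin{cond}\label{cond:drive}
$h(t+P_k/2)=-h(t)$ for all $t$, \ $h\geq P_k^{-43}$ on $[1,P_k/2-1]$, and $h$ is constant on $[P_k/5,P_k/4]$.
\end{cond}
\noindent A measurable function $\varphi:\RR\to[-1,1]$ is a \emph{wave} of level $k$ if it satisfies:
\begin{cond}\label{cond:wave}
$\varphi(t+P_k/2)=-\varphi(t)$ for all $t$, and $\varphi=m_k$ on $[2K_k,P_k/2-2K_k]$.
\end{cond}

A gate turns a drive into a wave. We will not need the shape of the wave near its changes of sign. What matters is that this shape is deterministic.

\begin{proposition}\label{prop:response}
For any drive $h$ of level $k$, there is a wave $\varphi$ of level $k$ with the following property. For any $t\in\RR$, the dynamics $Y$ of $G$ in the field $h$, started at time $t-P$ from any configuration, satisfies
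\[
|\EE\,\omega(Y(t))-\varphi(t)|\leq3P^{-50}.
\]
\end{proposition}

\begin{proof}
By Cond.~\ref{cond:drive}, $h$ takes a constant value $h_*$ on $[-3P/10,-P/4]$. For $|t|<2K$, let $\varphi(t)$ be the mean output at time $t$ of the dynamics in the field $h$ started from $\pi_{h_*}$ at time $-P/4$. Cond.~\ref{cond:wave} then defines $\varphi$ everywhere else. By spin-flip symmetry, it is enough to consider $t\in(-2K,P/2-2K]$.

If $|t|<2K$, then $t-P\leq-3P/10$. Since $P/20\geq K$, Prop.~\ref{prop:mix} shows that the law of $Y(-P/4)$ is within $P^{-50}$ of $\pi_{h_*}$. The error at time $t$ is thus at most $2P^{-50}$.

If $2K\leq t\leq P/2-2K$, then $P^{-43}\leq h\leq1$ on $[t-K,t]$. By monotonicity, $Y(t)$ lies between the configurations obtained from $Y(t-K)$ in the constant fields $P^{-43}$ and $1$. By Prop.~\ref{prop:static} and Prop.~\ref{prop:mix}, both have mean output within $3P^{-50}$ of $m_k$.
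\end{proof}

\section{Reading the space-time diagram from infinity}\label{sec:side}

\subsection{From slow waves to a faster drive}

The next lemma is the version of the introductory example that we will use.

\begin{lemma}\label{lem:average}
Let $\varphi$ be a wave of level $k+1$, and $P=P_k$. There is a bounded random variable $D$ such that the function $u(t)=\EE\,\varphi(t+D)$ satisfies: $|u|\leq1/P$, \ $u(t+P/2)=-u(t)$ for all $t$, \ $u\geq P^{-2}$ on $[1,P/2-1]$, and $u$ is constant on $[P/5,P/4]$.
\end{lemma}

\begin{proof}
Write $m=m_{k+1}$ and $K'=K_{k+1}$, and recall~\eqref{eq:scales}. Let $I$ be uniform on the $P$ integers of $[-\frac{P-1}2,\frac{P-1}2]$, and let $\psi(t)=\EE\,\varphi(t+IP)$. As $\varphi$ has period $P^2$, the function $\psi$ has period $P$. As $P$ is odd, we have $P^2/2\in P/2+P\ZZ$, so that $\psi(t+P/2)=-\psi(t)$.

For $|t|\leq P/2-2K'$, the value $\varphi(t+IP)$ is $m$ if $I>0$ and $-m$ if $I<0$. Hence $\psi(t)=\varphi(t)/P$ for these $t$. It follows that $|\psi|\leq1/P$ everywhere, and that $\psi=m/P$ on $[2K',P/2-2K']$. Now set
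\[
u_0(t)=\frac4P\int_{t-P/8}^{t+P/8}\psi(s)\,ds.
\]
Again $|u_0|\leq1/P$ and $u_0(t+P/2)=-u_0(t)$. Moreover:
\begin{itemize}
\item for $|t|\leq P/10$, we have $u_0(t)=8m(t-\tau)/P^2$, where $\tau=-\frac1{2m}\int_{-2K'}^{2K'}\varphi$ satisfies $|\tau|\leq3K'$;
\item for $P/10\leq t\leq2P/5$, comparing $P\psi$ with $m$ times the square wave of period $P$ gives $u_0(t)\geq4P^{-2}(mP/5-8K')\geq P^{-2}$;
\item for $P/7\leq t\leq P/3$, we have $u_0(t)=m/P$.
\end{itemize}
The first two points and the antiperiodicity show that $u_0\geq P^{-2}$ on $[\tau+1,\tau+P/2-1]$. We take $D=\tau+IP+U$, with $U$ uniform on $[-P/8,P/8]$ and independent of $I$. Then $u(t)=u_0(t+\tau)$ has the required properties.
\end{proof}

The field that an input receives from its children is random, and its fluctuations are much larger than its mean. They are nevertheless hidden by the thermal noise. For probability measures $Q'\ll Q$, write $\chi^2(Q'|Q)=\int(dQ'/dQ)^2dQ-1$. The quantity $1+\chi^2$ is multiplicative under products, and the total variation distance is at most $\sqrt{\chi^2}$. The next lemma is proved in Section~\ref{sec:annex}.

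\begin{lemma}\label{lem:chi}
Let $\{(s,Z)\}$ be the marked Poisson points of one site in a time interval of length $T\geq1$. On this interval, let $H$ be a measurable random process independent of these points, and let $h$ be a measurable function. Assume that $|H(s)-h(s)|\leq\delta$ and $|\EE H(s)-h(s)|\leq\delta'$ for all $s$, with $T\delta^2\leq1$. Then the laws $Q'$ of $\{(s,Z+H(s))\}$ and $Q$ of $\{(s,Z+h(s))\}$ satisfy
\[
\chi^2(Q'|Q)\leq C\,(T\delta'^2+T^2\delta^4).
\]
\end{lemma}

\subsection{The driven system and its two envelopes}

Fix $N\geq1$, and let $h_N$ be the square wave of period $P_N$, which is a drive of level $N$. We define drives $h_k$, waves $\varphi_k$ and random shifts $\Delta_k$ by downward induction. Given $h_k$, the wave $\varphi_k$ is the one of Prop.~\ref{prop:response}. Given $\varphi_{k+1}$, let $D_k$ and $u_k$ be provided by Lemma~\ref{lem:average}, let $U_k$ be uniform on $[0,P_k/2]$ and independent of $D_k$, and set
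\begin{equation}\label{eq:drive}
\begin{array}{lll}
h_k=P_k^{-40}u_k, & \Delta_k=D_k & \text{in model F},\\[3pt]
h_k=8(1+\lambda^2)P_k^{-41}u_k,\quad & \Delta_k=D_k-U_k\quad & \text{in model U}.
\end{array}
\end{equation}
In both cases $h_k$ satisfies Cond.~\ref{cond:drive}, and $|h_k|\leq P_k^{-40}$.

Each gate $G$ of level at most $N$ is given a random \emph{phase} $\Theta_G$, independently of the Poisson points and marks. The gate of level $0$ has phase $0$. The phase of a child of a gate $G$ of level $k$ is $\Theta_G$ plus a copy of $\Delta_k$, all these copies being independent.

Let $X$ be the Glauber dynamics on the finite graph formed by the gates of level at most $N$ and the weak links between them, each gate $G$ of level $N$ being in the field $t\mapsto h_N(t+\Theta_G)$. We bound $X$ by two envelopes, in the spirit of~\cite{BMM}.

\begin{definition}\label{def:env}
The processes $X^+$ and $X^-$ use the same points, marks and external fields as $X$, and the same couplings inside the gates. Let $\{x,y\}$ be a weak link of coupling $J$, where $x$ is the input and $y$ belongs to the child. In the update rule of $X^\pm$:
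\begin{itemize}
\item its contribution to the local field at $x$ is $JX_y^\pm$ if $J>0$, and $JX_y^\mp$ if $J<0$;
\item its contribution to the local field at $y$ is the constant $\pm|J|$.
\end{itemize}
\end{definition}

We run the three processes on the whole time axis. This makes sense because there are finitely many sites and the local fields are bounded. Almost surely, there are arbitrarily early unit time intervals during which every site is updated and all the marks exceed this bound. At the end of such an interval, all the spins equal $+1$ in the three processes, whatever happened before. Since the couplings inside the gates are non-negative, each later update preserves the inequalities
\begin{equation}\label{eq:sandwich}
X^-(t)\leq X(t)\leq X^+(t).
\end{equation}

The pair $(X^-,X^+)$ is generated sideways. The whole trajectory of a gate of level less than $N$ is a function of its own points and marks and of the trajectories of its children. Given the phase of a gate, the trajectories of its children are therefore i.i.d., and independent of the points and marks of that gate.

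Let $M_k^\pm(t)$ be the mean output at time $t$, in $X^\pm$, of a gate of level $k$ whose phase is set to $0$, the phases of its descendants being built from it as above. The Poisson processes are invariant under time shifts, so the mean output is $M_k^\pm(t+s)$ when the phase is $s$.

\subsection{One step in the space direction}

\begin{proposition}\label{prop:step}
In both models, for any $0\leq k\leq N$ and $t\in\RR$, we have $|M_k^\pm(t)-\varphi_k(t)|\leq P_k^{-15}$.
\end{proposition}

\begin{proof}
We argue by downward induction on $k$. Let $G$ be a gate of level $k$ and phase $0$, and write $P=P_k$. For an input $x$ of $G$, let $H_x^\pm(s)$ be the field that $x$ receives from outside $G$ in the process $X^\pm$. If $k=N$, then $H_x^\pm=h_N$. If $k<N$, we claim that for all $s$,
\begin{equation}\label{eq:input}
|H_x^\pm(s)-h_k(s)|\leq3P^{-40},\qquad|\EE H_x^\pm(s)-h_k(s)|\leq CP^{-70}.
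\end{equation}
The first bound holds because $|H_x^\pm|\leq2b\eps_k$. For the second one, write $M^\pm=M_{k+1}^\pm$. The induction hypothesis says that $|M^\pm-\varphi_{k+1}|\leq P^{-30}$.

$\bullet$ In model F, we have
\[
\EE H_x^\pm(s)=b\eps_k\,\EE M^\pm(s+D_k)=P^{-40}u_k(s)+O(P^{-70}),
\]
as claimed.

$\bullet$ In model U, consider a gate of level $k+1$ and phase $0$. Let $y_0^\pm,y_1^\pm,y_2^\pm$ be the means of its spins at $o,o',o''$ in $X^\pm$, as functions of time. The derivative of the mean of a spin is the mean of the hyperbolic tangent of its local field, minus the mean of the spin. Since $\frac12\tanh4=\lambda/(1+\lambda^2)$, this gives
\[
\dot y_1^\pm=-y_1^\pm+\frac{\lambda}{1+\lambda^2}(y_0^\pm+y_2^\pm),\qquad
\dot y_2^\pm=-y_2^\pm+\lambda y_1^\pm+O(\eps_k).
\]
As $2M^\pm=\lambda y_1^\pm+y_2^\pm$, we obtain
\[
2(1+\lambda^2)\dot M^\pm=\lambda^2y_0^\pm-y_2^\pm+O(\eps_k).
\]
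By~\eqref{eq:sandwich}, we also have $0\leq y_2^+-y_2^-\leq2(M^+-M^-)\leq4P^{-30}$. So the mean field that this gate exerts on the input to which it is linked is
\[
\eps_k^*y_0^\pm-\eps_ky_2^\mp=\eps_k\big(2(1+\lambda^2)\dot M^\pm+O(P^{-30})\big).
\]
It remains to average over the phase $\Delta_k=D_k-U_k$. Integrating first over $U_k$, we find
\[
\EE\dot M^\pm(s+\Delta_k)=\frac2P\,\EE\big[M^\pm(s+D_k)-M^\pm(s+D_k-P/2)\big]=\frac4Pu_k(s)+O(P^{-30}).
\]
Summing over the $b$ children linked to $x$ and using~\eqref{eq:drive}, we get~\eqref{eq:input}.

$\bullet$ We now treat both models together. Fix $t$ and one of the two envelopes, and write $H_x$ for its input fields. By monotonicity, its restriction to $G$ at time $t$ lies between two processes that use the same points, marks and outside fields, restarted at time $t-P$ from all minus and from all plus. Let $Y$ be one of them. It is enough to show that $\EE\,\omega(Y(t))$ is within $P^{-15}$ of $\varphi_k(t)$. We modify $Y$ twice.

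First, if $k\geq1$, we remove the constant fields that stand for the parent of $G$. They act on at most two sites, and have size at most $\eps_{k-1}\leq P^{-20}$. The density of the marks is at most $1/2$, so the probability that this changes an update during $[t-P,t]$ is at most $P^{-19}$.

Second, if $k<N$, we replace each $H_x$ by $h_k$. The trajectory depends on $H_x$ only through the points $(s,Z+H_x(s))$ of the site $x$. These point processes are independent of each other, and of the points of the other sites of $G$. By Lemma~\ref{lem:chi} and~\eqref{eq:input}, with $T=P$, the replacement has $\chi^2\leq CP^{-139}$ for each input. There are at most $P^{100}$ inputs, so the law of the trajectory changes in total variation by at most
\[
\Big(\big(1+CP^{-139}\big)^{P^{100}}-1\Big)^{1/2}\leq P^{-19}.
\]

The modified process is the one of Prop.~\ref{prop:response}, with the drive $h_k$. Hence
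\[
|\EE\,\omega(Y(t))-\varphi_k(t)|\leq4P^{-19}+3P^{-50}\leq P^{-15}.\qedhere
\]
\end{proof}

\section{Periodic orbits and invariant laws that are not Gibbs}\label{sec:end}

In this section, $P=P_0$, and $\omega$ is the output of the gate of level $0$, seen as a local function on $\{-1,1\}^{\ZZ^d}$. The semigroup $S(t)$ is that of the infinite system, which has no external field.

\begin{proposition}\label{prop:orbit}
In both models, there is a probability measure $\nu$ such that $\nu S(P)=\nu$ and
\begin{equation}\label{eq:osc}
\nu S(t)(\omega)\geq\tfrac12\quad\text{and}\quad\nu S(t+P/2)(\omega)\leq-\tfrac12\qquad\text{for all }t\in[P/8,3P/8]+P\NN.
\end{equation}
\end{proposition}

\begin{proof}
For each $N$, let $X^{(N)}$ be the process $X$ of Section~\ref{sec:side}. By~\eqref{eq:sandwich} and Prop.~\ref{prop:step}, $\EE\,\omega(X^{(N)}(t))$ is within $P^{-15}$ of a wave of level $0$. Since $m_0\geq2/3$, it is at least $1/2$ on $[P/8,3P/8]+P\ZZ$, and at most $-1/2$ half a period later.

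Let $\nu_N$ be the law of $X^{(N)}(0)$, completed by $+1$ on the rest of $\ZZ^d$. Run the infinite dynamics from this configuration, with the same points and marks. For fixed $t\geq0$, the value of $\omega$ at time $t$ is found by following the updates backwards in time. As the degrees are bounded, this exploration almost surely visits finitely many sites. If it visits no gate of level $N$ or more, the infinite dynamics and $X^{(N)}$ give the same value. Therefore
\[
\nu_NS(t)(\omega)-\EE\,\omega(X^{(N)}(t))\longrightarrow0\qquad\text{as }N\to\infty.
\]
By the Feller property, any weak limit point $\nu_\infty$ of $(\nu_N)$ satisfies~\eqref{eq:osc}. So does any weak limit point $\nu$ of $\frac1r\sum_{l=0}^{r-1}\nu_\infty S(lP)$ as $r\to\infty$, and such a measure also satisfies $\nu S(P)=\nu$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{theo:ferro} and~\ref{theo:unique}]
We use model F for Theorem~\ref{theo:ferro}, and model U for Theorem~\ref{theo:unique}. The latter has a unique Gibbs measure by Prop.~\ref{prop:unique}. In both cases, Prop.~\ref{prop:orbit} gives a periodic orbit. Set
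\[
\bar\nu=\frac1P\int_0^P\nu S(t)\,dt,\qquad\nu'=\frac4P\int_{P/8}^{3P/8}\nu S(t)\,dt.
\]
The measure $\bar\nu$ is invariant, and $\nu'$ has a density $f\leq4$ with respect to $\bar\nu$.

Suppose that $\bar\nu$ is reversible. Then $S(t)$ is a strongly continuous semigroup of self-adjoint contractions of $L^2(\bar\nu)$. By the spectral theorem,
\[
\nu'S(t)(\omega)=\langle f,S(t)\omega\rangle_{L^2(\bar\nu)}
\]
converges as $t\to\infty$. But by~\eqref{eq:osc}, this quantity is at least $1/2$ for $t\in P\NN$, and at most $-1/2$ for $t\in P/2+P\NN$. So $\bar\nu$ is not reversible, and consequently it is not a Gibbs measure.
\end{proof}

\section{Annex: proofs of Lemmas~\ref{lem:wire} and~\ref{lem:chi}}\label{sec:annex}

\subsection{Proof of Lemma~\ref{lem:wire} (wires)}

Write $L=5\cdot2^j$ and $\ell=j+3$, so that $L\leq2^\ell$.

\medskip
$\bullet$ The first point is Peierls' argument. If the terminal spins differ, there is a minimal set $\Gamma$ of edges separating the terminals such that each edge of $\Gamma$ joins opposite spins. For a given $\Gamma$ with $r$ edges, flipping the spins on one side shows that this has probability at most $e^{-4r}$.

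By planar duality, $\Gamma$ corresponds to a self-avoiding dual path going from the bottom side of the rectangle to one of the three other sides. If $r\leq\ell$, this path cannot reach the top side, so it starts within distance $r$ of a terminal, and there are at most $2r\leq2^r$ choices for its first edge. If $r>\ell$, there are at most $L\leq2^r$ choices. In both cases there are at most $6^r$ sets $\Gamma$. Hence
\[
\frac{1-\rho_j}2\leq\sum_{r\geq1}(6e^{-4})^r\leq\frac18.
\]

$\bullet$ The second point is the cut-width bound of~\cite{BKMP}, which we repeat in order to include the fields. Let $\pi$ be the equilibrium measure, and $R\leq C(j+1)2^j$ the number of sites. Order the sites, beginning with the tail and continuing column by column, so that at most $\ell+2$ edges leave any initial segment. Join two configurations $\sigma,\sigma'$ by the path that corrects their differences in this order.

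Suppose that this path uses the flip of the site $x$ in the configuration $\zeta$. Then $\zeta$ equals $\sigma'$ before $x$, and $\sigma$ from $x$ on. Let $\zeta^*$ be the configuration with the opposite choices. Given $(\zeta,x)$, it determines $(\sigma,\sigma')$. When comparing $\pi(\sigma)\pi(\sigma')$ with $\pi(\zeta)\pi(\zeta^*)$, the fields and the edges that are not cut cancel out, and we get
\[
\pi(\sigma)\pi(\sigma')\leq e^{8(\ell+2)}\pi(\zeta)\pi(\zeta^*).
\]
Let $\zeta^x$ denote $\zeta$ flipped at $x$. The Cauchy--Schwarz inequality along the paths gives, for any function $g$,
\[
\mathrm{Var}_\pi(g)\leq\frac R2\,e^{8(\ell+2)}\sum_{\zeta,x}\pi(\zeta)\big(g(\zeta^x)-g(\zeta)\big)^2.
\]
The flip rates are at least $1/C$, so the inverse of the spectral gap is at most $CRe^{8j}$. Since $\min\pi\geq e^{-CR}$, the distance to equilibrium at time $t$ is at most $\exp\big(CR-t/(CRe^{8j})\big)$. Finally $e^8<2^{11.6}$, so that $R^2e^{8j}\leq C2^{14j}$, and the result follows.\qed

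\subsection{Proof of Lemma~\ref{lem:chi} (weak random fields)}

We use the second moment method for mixtures, see~\cite{IS}. Subtracting $h(s)$ from all the marks, we may assume that $h=0$. Then
\[
\frac{dQ'}{dQ}=\EE_H\prod_{(s,Z)}\frac{p(Z-H(s))}{p(Z)}.
\]
Let $H'$ be an independent copy of $H$. By the exponential formula for Poisson processes,
\[
1+\chi^2(Q'|Q)=\EE\,e^{\Xi},\qquad\Xi=\int\kappa\big(H(s),H'(s)\big)\,ds,
\]
where, with the change of variable $y=\tanh z$,
\[
1+\kappa(a,a')=\int_\RR\frac{p(z-a)p(z-a')}{p(z)}\,dz
=\frac12\int_{-1}^1\frac{dy}{(\cosh a-y\sinh a)^2(\cosh a'-y\sinh a')^2}.
\]
The function $\kappa$ is smooth, vanishes when $a=0$ or $a'=0$, and satisfies $\kappa(-a,-a')=\kappa(a,a')$. Its Taylor expansion thus gives $\kappa(a,a')=c\,aa'+O(\delta^4)$ for $|a|,|a'|\leq\delta\leq1$, where $c$ is a constant. By independence of $H$ and $H'$,
\[
\EE\,\Xi\leq CT(\delta'^2+\delta^4),\qquad\text{while}\qquad|\Xi|\leq CT\delta^2\leq C.
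\]
We conclude that $\EE\,e^\Xi-1\leq\EE\,\Xi+C\,\EE\,\Xi^2\leq C(T\delta'^2+T^2\delta^4)$.\qed

\end{document}
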